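\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Rm}{Rm}

\title{Remainder terms in the topological bound for the Yang--Mills energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a bundle of instanton number $k\ge0$ over $\Sp^4$ the Yang--Mills energy is at least $8\pi^2k$, with equality exactly for instantons. We prove that the excess energy is at least $\alpha/(k+1)$ times the squared $L^2$-distance of the curvature from the curvatures of instantons, where $\alpha>0$ is universal. If the excess is smaller than $16\pi^2$, we also bound the $H^1$-distance of the connection itself. The exponent, the dependence on $k$ and the threshold $16\pi^2$ are all optimal.
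\end{abstract}

\maketitle

\section{Introduction}

This note concerns the inequality
\begin{equation}\label{eq:top}
\int_{\Sp^4}|F_A|^2\,dv\ \ge\ 8\pi^2k
\end{equation}
for the curvature $F_A$ of a connection $A$ of class $H^1$ on a principal $G$-bundle $P\to\Sp^4$. Here $G$ is a compact, simple, simply connected Lie group, and $|F|^2=\sum_{i<j}|F_{ij}|^2$. The invariant norm on the Lie algebra is normalized so that long roots have length $\sqrt2$; for $G=SU(n)$ this means $|X|^2=-\operatorname{tr}X^2$. The bundle is classified by its instanton number $k\in\mathbb Z$, and
\begin{equation}\label{eq:cw}
\|F_A^-\|_2^2-\|F_A^+\|_2^2=8\pi^2k,
\end{equation}
where $F_A^\pm$ are the self-dual and anti-self-dual parts of $F_A$. We choose the orientation so that $k\ge0$. The deficit in \eqref{eq:top} is then
$$
\delta(A):=\|F_A\|_2^2-8\pi^2k=2\|F_A^+\|_2^2,
$$
and the optimizers are the \emph{instantons}, that is, the elements of
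$$
\cM:=\{B\,:\,B\text{ is an $H^1$-connection on $P$ with }F_B^+=0\}.
$$
Each of them is gauge equivalent to a smooth connection \cite{Uh}. The first example, with $k=1$, was found by Belavin, Polyakov, Schwartz and Tyupkin \cite{BPST}. Instantons exist for every $G$ and every $k\ge0$ \cite{JNR,AHS}, and for the classical groups all of them are given by the construction in \cite{ADHM}.

Like the Sobolev inequality, \eqref{eq:top} is conformally invariant, and its optimizers form a non-compact set. For the Sobolev inequality, Brezis and Lieb \cite{BrL} asked whether the deficit controls the squared distance to the optimizers. Bianchi and Egnell \cite{BE} showed that it does, and Chen, Frank and Weth \cite{CFW} extended this to all fractional orders. We settle the corresponding question for \eqref{eq:top}.

\begin{theorem}\label{thm:main}
There is a universal constant $\alpha>0$, independent of $G$ and $k$, such that every $H^1$-connection $A$ on $P$ satisfies
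\begin{equation}\label{eq:main}
2\,d^2(A,\cM)\ \ge\ \int_{\Sp^4}|F_A|^2\,dv-8\pi^2k\ \ge\ \frac{\alpha}{k+1}\,d^2(A,\cM),
\end{equation}
where $d(A,\cM)=\inf\{\|F_A-F_B\|_2\,:\,B\in\cM\}$.
\end{theorem}

The first inequality shows that the exponent $2$ cannot be lowered. By stereographic projection, \eqref{eq:main} may equally be read on $\R^4$.

We outline the proof. Here, as in \cite{CFW}, the second variation of a conformally invariant functional can be examined in any conformally equivalent geometry, and in a well chosen one its non-degeneracy becomes transparent. In \cite{CFW} the round sphere serves for all optimizers, because they form a single orbit of the symmetry group. This fails for instantons with $k\ge2$, which can moreover bubble at many points and scales. We therefore let the geometry vary. Non-degeneracy amounts to solving $d_A^+a=f$ with an estimate in terms of $\|f\|_2$. The usual ansatz $a=d_A^*v$ leads to a second order equation for $v$, and the difficulty is that in four dimensions $f\in L^2$ just fails to make $v$ bounded. Using the sharp Sobolev inequality, we find a conformal metric whose scalar curvature dominates both $|F_A^+|$ and $|f|$ pointwise. In this metric the maximum principle bounds $v$ by a multiple of $\|f\|_2$. The resulting estimate is uniform over all connections of small deficit, so a damped Newton iteration can take the place of the concentration compactness step in \cite{BE,CFW}. In particular, $\alpha$ is computable.

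Several of these tools have a history. The ansatz $a=d_A^*v$, and the use of a bound on $\sup|v|$ to control $a$, are due to Taubes \cite{T1,T2}; see also Donaldson \cite{Do}. In that approach the supremum is controlled by a norm of $F_A^+$ stronger than the $L^2$-norm. Absorbing a curvature term into the scalar curvature by a conformal change is an idea of Gursky \cite{Gu}, which Gursky, Kelleher and Streets \cite{GKS} applied to $F_A^+$ to prove a sharp gap theorem. What we add is that the right side $f$ is absorbed as well.

The closest earlier results are the following. Feehan \cite{Fe} proved {\L}ojasiewicz inequalities with the optimal exponent near regular instantons, with constants whose dependence on the bundle is not quantified. Following work of Waldron \cite{Wa}, Dayaprema and Waldron \cite{DW} showed that for $G=SU(n)$ the Yang--Mills flow retracts $\{\delta<16\pi^2\}$ onto the instantons. In two dimensions, stability of vortices was studied by Halavati \cite{Ha}. For maps $\Sp^2\to\Sp^2$ the analogue of \eqref{eq:main} holds in degree one \cite{BMS,To} but fails in higher degree \cite{DSW}, where Rupflin \cite{Ru} found a sharp substitute with a logarithmic loss. Theorem~\ref{thm:main} shows that no such loss occurs for instantons. For the Sobolev inequality, the optimal dependence of the constant on the dimension was determined in \cite{DEFFL}; see also \cite{ZZ} and the survey \cite{DE}. We know of no earlier result, in either direction, on the order of the constant in \eqref{eq:main} as a function of $k$.

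Theorem~\ref{thm:main} will be deduced from a bound on the connection itself. For a $1$-form $a$ with values in the adjoint bundle $\ad P$ we put
$$
\|a\|_A^2:=\int_{\Sp^4}\bigl(|\nabla_Aa|^2+|a|^2\bigr)\,dv .
$$

\begin{theorem}\label{thm:conn}
There is a universal constant $C$ with the following property. If $A$ is an $H^1$-connection on $P$ and $\delta(A)=16\pi^2\theta^2$ with $0\le\theta<1$, then there is $B\in\cM$ such that
\begin{align}
\|A-B\|_A^2+\|F_A-F_B\|_2^2&\le \frac{C\,(k+1)}{(1-\theta)^4}\,\delta(A),\label{eq:H1}\\
\|A-B\|_4^2&\le \frac{C\sqrt{k+1}}{(1-\theta)^2}\,\delta(A).\label{eq:L4}
\end{align}
\end{theorem}

Our last result says that neither the powers of $k$ nor the threshold can be improved.

\begin{theorem}\label{thm:opt}
Let $G=SU(2)$.
\begin{enumerate}
\item[(i)] There are universal constants $c>0$ and $k_0$ such that, for each $k\ge k_0$, there are smooth connections $A$ with arbitrarily small $\delta(A)>0$ for which every $B\in\cM$ satisfies
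\begin{gather*}
\|F_A-F_B\|_2^2\ge c\,k\,\delta(A),\qquad \|A-B\|_A^2\ge c\,k\,\delta(A),\\
\|A-B\|_4^2\ge c\sqrt k\,\delta(A).
\end{gather*}
\item[(ii)] For each $k\ge0$ there are smooth connections $A_m$ with $\delta(A_m)\to16\pi^2$ and $\inf_{B\in\cM}\|A_m-B\|_4\to\infty$.
\end{enumerate}
\end{theorem}

Part (ii) is related to the known failure of global gauges controlled in $L^4$; see \cite{PR}.

Section~\ref{sec:prelim} collects the conformal geometry that we need and two estimates. Theorems~\ref{thm:main} and~\ref{thm:conn} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:opt} in Section~\ref{sec:opt}.

Two questions remain open: the best value of $\alpha$, and the true rate at which the constants in Theorem~\ref{thm:conn} blow up as $\theta\to1$.

\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ denote universal positive constants that may change from line to line, and we abbreviate $K:=\sqrt{k+1}$. Unless stated otherwise, norms refer to the round metric $g_0$, whose scalar curvature is $12$. We write $\Omega^1$ and $\Omega^+$ for the spaces of smooth $\ad P$-valued $1$-forms and self-dual $2$-forms. Our normalization gives $|[X,Y]|\le\sqrt2|X||Y|$ on the Lie algebra, which is why no constant depends on $G$. We recall that
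\begin{equation}\label{eq:expand}
F_{A+a}=F_A+d_Aa+\tfrac12[a\wedge a],
\end{equation}
and that $\|a\|_4\le C\|a\|_A$ by the inequalities of Kato and Sobolev.

Let $g=u^2g_0$ with $u$ smooth and positive. Then $dv_g=u^4dv$, while $|a|_g=u^{-1}|a|$ for $1$-forms and $|f|_g=u^{-2}|f|$ for covariant $2$-tensors. Hence $\|a\|_4$ and $\|f\|_2$ do not depend on $u$. Neither does the operator $d_A^+$, the self-dual part of $d_A$. The scalar curvature of $g$ is
\begin{equation}\label{eq:scal}
R_g=u^{-3}(-6\Delta u+12u).
\end{equation}
The operator in \eqref{eq:scal} obeys the sharp Sobolev inequality \cite{Au,Ta}
\begin{equation}\label{eq:sob}
\int_{\Sp^4}\bigl(6|\nabla\psi|^2+12\psi^2\bigr)\,dv\ge Y\|\psi\|_4^2,\qquad Y=12\,|\Sp^4|^{1/2}=4\sqrt3\,\sqrt{8\pi^2}.
\end{equation}
Since $g$ has no Weyl curvature, the Chern--Gauss--Bonnet formula reads
$$
\int_{\Sp^4}\bigl(\tfrac16R_g^2-2|E_g|_g^2\bigr)\,dv_g=64\pi^2,
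$$
where $E_g$ is the trace-free Ricci tensor. The full curvature tensor therefore satisfies
\begin{equation}\label{eq:gb}
\|\Rm_g\|_{2,g}\le C\|R_g\|_{2,g}.
\end{equation}

For the rest of this section $A$ is smooth, and $\nabla$, adjoints and pointwise norms are formed with $A$ and $g$. The Weitzenb\"ock formula on $\Omega^+$, see \cite{BoL,FU}, is
\begin{equation}\label{eq:weitz}
2d_A^+d_A^*v=\nabla^*\nabla v+\tfrac13R_g\,v+\cF v .
\end{equation}
To describe $\cF$, write $F_A^+=\sum F_i\eta_i$ and $v=\sum v_i\eta_i$ in an orthonormal basis $\eta_1,\eta_2,\eta_3$ of $\Lambda^+$. Then $\cF v=\pm\sqrt2\sum\epsilon_{ijl}[F_i,v_j]\,\eta_l$, with a sign depending on the orientation of the basis. Thus $\cF$ is symmetric and, as in \cite{BoL,GKS},
\begin{equation}\label{eq:alg}
|\langle\cF v,v\rangle|\le2\sqrt2\,|F_A^+|\Bigl(\sum_{j<l}|[v_j,v_l]|^2\Bigr)^{1/2}\le\frac4{\sqrt3}\,|F_A^+|\,|v|^2 .
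\end{equation}

The first lemma lets us return from $g$ to the round metric without any information about $u$ itself.

\begin{lemma}\label{lem:back}
Every $a\in\Omega^1$ satisfies
$$
\|a\|_A^2\le C\bigl(\|\nabla a\|_{2,g}^2+\|R_g\|_{2,g}\|a\|_4^2\bigr).
$$
\end{lemma}

\begin{proof}
Let $w=\log u$. The analogue of \eqref{eq:scal} for $g_0=e^{-2w}g$ is
$$
12u^{-2}+6|dw|^2=6\Delta_gw+R_g .
$$
We multiply this by $|a|^2$, integrate by parts, and use $12|dw||a||\nabla a|\le3|dw|^2|a|^2+12|\nabla a|^2$. This gives
$$
\int\bigl(12u^{-2}+3|dw|^2\bigr)|a|^2\,dv_g\le12\|\nabla a\|_{2,g}^2+\|R_g\|_{2,g}\|a\|_4^2 .
$$
Now $\int u^{-2}|a|^2\,dv_g$ is the squared $L^2$-norm of $a$ in the round metric. The covariant derivatives of $a$ with respect to $g$ and $g_0$ differ by a tensor of length at most $C|dw||a|$. The claim follows from the conformal invariance of the $L^2$-norm of $2$-tensors.
\end{proof}

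The second lemma is a form of the Gagliardo--Nirenberg inequality that involves no Sobolev constant of $g$.

\begin{lemma}\label{lem:GN}
Let $v\in\Omega^+$ with $|v|\le\mu$, and put $\Gamma=\|\Rm_g\|_{2,g}+\|F_A\|_2$. Then
$$
\|\nabla v\|_{4,g}^2\le4\mu\|\nabla^2v\|_{2,g},\qquad \|\nabla^2v\|_{2,g}\le C\bigl(\|\nabla^*\nabla v\|_{2,g}+\Gamma\mu\bigr).
$$
\end{lemma}

\begin{proof}
Since $|\nabla^*\nabla v|\le2|\nabla^2v|$, an integration by parts gives
$$
\int|\nabla v|^4\,dv_g=\int\bigl\langle v,\nabla^*(|\nabla v|^2\nabla v)\bigr\rangle\,dv_g\le4\mu\int|\nabla v|^2|\nabla^2v|\,dv_g .
$$
The first bound follows by the Cauchy--Schwarz inequality.

Next regard $\nabla v$ as a $1$-form with values in $\Lambda^+\otimes\ad P$. The curvature of this bundle has operator norm at most $C\kappa$, where $\kappa=|\Rm_g|+|F_A|$. Hence the exterior covariant derivative of $\nabla v$ has length at most $C\kappa|v|$. The integrated Weitzenb\"ock formula for bundle-valued $1$-forms \cite{BoL} yields
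\begin{align*}
\|\nabla^2v\|_{2,g}^2&\le\|\nabla^*\nabla v\|_{2,g}^2+C\int\bigl(\kappa^2|v|^2+\kappa|\nabla v|^2\bigr)\,dv_g\\
&\le\|\nabla^*\nabla v\|_{2,g}^2+C\Gamma^2\mu^2+C\Gamma\|\nabla v\|_{4,g}^2 .
\end{align*}
By the first bound, the last term is at most $\frac12\|\nabla^2v\|_{2,g}^2+C\Gamma^2\mu^2$.
\end{proof}

\section{Proof of the remainder term inequalities}\label{sec:proof}

We begin with the linearized problem. At an instanton $B$ the quadratic part of $\delta(B+a)$ is $2\|d_B^+a\|_2^2$. The following proposition shows that this form controls the distance of $a$ from $\ker d_B^+$, uniformly in $B$. It applies equally to connections that are not instantons.

\begin{proposition}\label{prop:lin}
Let $0\le\theta<1$ and $\mu=(1-\theta)^{-1}$, and let $A$ be a smooth connection with $\|F_A^+\|_2^2\le8\pi^2\theta^2$. For every $f\in\Omega^+$ there is $a\in\Omega^1$ with
\begin{equation}\label{eq:lin}
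d_A^+a=f,\qquad\|a\|_A\le CK\mu\,\|f\|_2,\qquad\|a\|_4\le CK^{1/2}\mu\,\|f\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\|f\|_2=1$. Let $\tau=(1-\theta)Y/2$. By the value of $Y$ in \eqref{eq:sob}, the continuous function $4\sqrt3|F_A^+|+\tau|f|$ has $L^2$-norm at most $\theta Y+\tau<Y$. We can therefore choose a smooth function $V$ with
$$
V>4\sqrt3\,|F_A^+|+\tau|f|\qquad\text{and}\qquad\|V\|_2\le Y.
$$
Let $t$ be the lowest eigenvalue of $-6\Delta+12-V$ on $\Sp^4$, and let $u>0$ be a corresponding eigenfunction. H\"older's inequality and \eqref{eq:sob} give $t\ge0$, and a constant trial function gives $t\le12$. By \eqref{eq:scal}, the metric $g=u^2g_0$ has scalar curvature $R_g=u^{-2}(V+t)$. Consequently,
\begin{equation}\label{eq:adapt}
q:=\frac{R_g}3-\frac4{\sqrt3}|F_A^+|_g>\frac\tau3|f|_g\qquad\text{and}\qquad\|R_g\|_{2,g}=\|V+t\|_2\le2Y .
\end{equation}

We now work in the metric $g$. By \eqref{eq:weitz}, \eqref{eq:alg} and \eqref{eq:adapt}, the self-adjoint elliptic operator $d_A^+d_A^*$ on $\Omega^+$ is strictly positive. So there is $v\in\Omega^+$ with $d_A^+d_A^*v=f$, that is,
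\begin{equation}\label{eq:v}
\nabla^*\nabla v+\tfrac13R_g\,v+\cF v=2f .
\end{equation}
At a maximum point of $|v|_g$ we have $\langle\nabla^*\nabla v,v\rangle\ge0$, and hence $q|v|_g^2\le2|f|_g|v|_g$. In view of \eqref{eq:adapt}, this proves
$$
\sup|v|_g\le6/\tau\le\mu .
$$
Inserting this into \eqref{eq:v}, we get $\|\nabla^*\nabla v\|_{2,g}\le C\mu$. By \eqref{eq:cw}, \eqref{eq:gb} and \eqref{eq:adapt}, the quantity $\Gamma$ in Lemma~\ref{lem:GN} is at most $CK$. That lemma gives
$$
\|\nabla^2v\|_{2,g}\le CK\mu,\qquad\|\nabla v\|_{4,g}^2\le CK\mu^2 .
$$

Let $a=d_A^*v$, with the adjoint taken in $g$. Then $d_A^+a=f$, and pointwise $|a|_g\le C|\nabla v|_g$ and $|\nabla a|_g\le C|\nabla^2v|_g$. The bound on $\|a\|_4$ follows by conformal invariance, and the bound on $\|a\|_A$ follows from Lemma~\ref{lem:back}.
\end{proof}

A full Newton step based on \eqref{eq:lin} is useful only when $\|F_A^+\|_2$ is small compared to $1/K$. Short steps avoid this restriction, and their total length does not depend on the step size.

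\begin{proof}[Proof of Theorem~\ref{thm:conn}]
We may assume $\theta>0$. Let $\mu=(1-\theta)^{-1}$ and $\eps=\|F_A^+\|_2<\sqrt{8\pi^2}$, and suppose first that $A$ is smooth. We construct smooth connections $A_j$, starting from $A_0=A$, such that $\eps_j:=\|F_{A_j}^+\|_2\le\eps$.

Given $A_j$, Proposition~\ref{prop:lin} provides $a_j\in\Omega^1$ with
\begin{equation}\label{eq:aj}
d_{A_j}^+a_j=-F_{A_j}^+,\qquad\|a_j\|_{A_j}\le CK\mu\eps_j,\qquad\|a_j\|_4\le CK^{1/2}\mu\eps_j .
\end{equation}
In particular, $\|[a_j\wedge a_j]\|_2\le C_1K\mu^2\eps\,\eps_j$ with a universal $C_1$. Fix $\sigma\in(0,1]$ with $\sigma C_1K\mu^2\eps\le1$, and put $A_{j+1}=A_j+\sigma a_j$. By \eqref{eq:expand},
$$
F_{A_{j+1}}^+=(1-\sigma)F_{A_j}^++\tfrac12\sigma^2[a_j\wedge a_j]^+,
$$
so $\eps_{j+1}\le(1-\sigma/2)\eps_j$. The construction can therefore be continued indefinitely, and
\begin{equation}\label{eq:sum}
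\sigma\sum_{j\ge0}\eps_j\le2\eps .
\end{equation}

From \eqref{eq:aj} and \eqref{eq:sum} we obtain $\|A_j-A\|_4\le CK^{1/2}\mu\eps$ for all $j$. Hence
$$
\|a_j\|_A\le\|a_j\|_{A_j}+C\|A_j-A\|_4\|a_j\|_4\le CK\mu^2\eps_j .
$$
Using \eqref{eq:sum} again, we see that $A_j$ converges in $H^1$ to a connection $B$ with
$$
\|A-B\|_A\le CK\mu^2\eps,\qquad\|A-B\|_4\le CK^{1/2}\mu\eps .
$$
Since $F_{A_j}\to F_B$ in $L^2$ and $\eps_j\to0$, we have $B\in\cM$. By \eqref{eq:expand},
\begin{equation}\label{eq:curv}
\|F_A-F_B\|_2\le C\|A-B\|_A+C\|A-B\|_4^2,
\end{equation}
and the right side is at most $CK\mu^2\eps$. As $\delta(A)=2\eps^2$, this proves \eqref{eq:H1} and \eqref{eq:L4}.

If $A$ is only of class $H^1$, we apply the result to a smooth connection $A'$ close to $A$ in $H^1$. As $A'\to A$, we have $\delta(A')\to\delta(A)>0$ and $F_{A'}\to F_A$ in $L^2$, and the ratio of the norms $\|\cdot\|_{A'}$ and $\|\cdot\|_A$ tends to $1$ uniformly. So the instanton obtained from a sufficiently close $A'$ satisfies \eqref{eq:H1} and \eqref{eq:L4} with $C$ doubled.
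\end{proof}

\begin{remark}
The sphere entered only through the vanishing of the self-dual Weyl tensor $W^+$, the positivity of the scalar curvature, and \eqref{eq:sob} and \eqref{eq:gb}. The same proof therefore gives Theorem~\ref{thm:conn} on any closed, connected, oriented four-manifold with $W^+=0$ and Yamabe constant $Y>0$. There one puts $\delta(A)=2\|F_A^+\|_2^2$ and $\theta=4\sqrt3\|F_A^+\|_2/Y$, replaces $k+1$ by $1+\|F_A\|_2^2$, and lets $C$ depend on the Riemannian manifold. The right side of \eqref{eq:gb} acquires an additive constant, which is harmless.
\end{remark}

We can now pass to arbitrary deficits.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every $B\in\cM$ we have
$$
\delta(A)=2\|(F_A-F_B)^+\|_2^2\le2\|F_A-F_B\|_2^2,
$$
which is the first inequality. If $\delta(A)\le4\pi^2$, the second one follows from \eqref{eq:H1}, since then $\theta\le1/2$. If $\delta(A)>4\pi^2$, any $B\in\cM$ satisfies
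$$
\|F_A-F_B\|_2^2\le2\|F_A\|_2^2+2\|F_B\|_2^2=32\pi^2k+2\delta(A)\le(8k+2)\,\delta(A).\qedhere
$$
\end{proof}

\section{Optimality of the remainder terms}\label{sec:opt}

In this section we prove Theorem~\ref{thm:opt}, so $G=SU(2)$. Part (i) comes from an instanton made of many small, evenly distributed lumps. We will find a perturbation of its curvature that can be undone only by changing a fixed proportion of the lumps.

Let $n=k+1$ be large. Distances $|x-y|$ and balls refer to the Euclidean metric of $\R^5\supset\Sp^4$. Choose points $x_1,\dots,x_n\in\Sp^4$ at mutual distance at least $2\rho$, where $\rho=c_0n^{-1/4}$ with a universal $c_0>0$. Let $D_i\subset\Sp^4$ be the open ball of radius $\rho$ about $x_i$, and define
$$
\varphi(x)=\frac1n\sum_{i=1}^n|x-x_i|^{-2}\ \ge\ \frac14 .
$$
Away from the points $x_i$ we have $-6\Delta\varphi+12\varphi=0$, so the conformally flat metric $\varphi^2g_0$ is scalar flat. Its Levi-Civita connection on the positive spinor bundle is therefore anti-self-dual. It extends smoothly across the $x_i$ to an instanton $B_0$ with instanton number $n-1=k$. This is the solution of Jackiw, Nohl and Rebbi \cite{JNR}; see also \cite{AHS}. We write $F=F_{B_0}$ and $D=d_{B_0}$, and we set
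$$
r=n^{-1/2},\qquad U=\bigcup_{i=1}^n\{x\in\Sp^4\,:\,r/2<|x-x_i|<3r\}.
$$
Note that $|U|\le Cnr^4=C/n$.

\begin{lemma}\label{lem:test}
Let $n$ be sufficiently large. At each point of $U$, the maps $F:\Lambda^-\to\ad P$ and $[F\wedge\,\cdot\,]:\Lambda^1\otimes\ad P\to\Lambda^3\otimes\ad P$ are bijective. Moreover, there is $\omega\in\Omega^+$ such that $\beta:=D^*\omega$ has compact support in $U$,
\begin{equation}\label{eq:test1}
\|\omega\|_2\ge c,\qquad\|\beta\|_{4/3}\le Cn^{-1/4},
\end{equation}
and every smooth $\ad P$-valued $1$-form $e$ on $U$ satisfies
\begin{equation}\label{eq:test2}
\Bigl|\int_U\langle e,\beta\rangle\,dv\Bigr|\le Cn^{-1/2}\|De\|_{L^2(U)} .
\end{equation}
\end{lemma}

\begin{proof}
For $x\in D_i$, $j\ne i$ and $x'\in D_j$ we have $|x-x'|\le2|x-x_j|$. Hence
\begin{equation}\label{eq:bg}
c\le\frac1n\sum_{j\ne i}|x-x_j|^{-2}\le\frac{C}{n\rho^4}\int_{\Sp^4}|x-x'|^{-2}\,dv(x')\le C\qquad\text{on }D_i .
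\end{equation}
Take stereographic coordinates $z$ centred at $x_i$, in which $g_0=(1+|z|^2/4)^{-2}|dz|^2$, and put $y=z/r$. Then
$$
\varphi^2g_0=r^2\bigl(|y|^{-2}+h_i(y)\bigr)^2|dy|^2 .
$$
Here $h_i$ is harmonic, and by \eqref{eq:bg} it lies between two universal positive constants on $\{|y|\le c\rho/r\}$. Since $\rho/r\to\infty$, it follows that $h_i-h_i(0)\to0$ in $C^3(\{|y|\le4\})$ as $n\to\infty$, uniformly in $i$.

If $h_i$ is replaced by the constant $h_i(0)$, the connection becomes the standard instanton of \cite{BPST} with scale $h_i(0)^{-1/2}$. Its curvature is at each point a non-zero multiple of an isometry $\Lambda^-\to\mathfrak{su}(2)$. For such a curvature, $[F\wedge\,\cdot\,]$ is a multiple of the map
$$
(e_j)_{j=1}^3\mapsto\Bigl(\sum_{i,j}\epsilon_{ijl}J_ie_j\Bigr)_{l=1}^3
$$
on $(\R^4)^3$, where $J_1,J_2,J_3$ satisfy the quaternion relations. This map has the eigenvalue $2$ on the subspace $\{e_j=J_j\xi:\xi\in\R^4\}$ and the eigenvalue $-1$ on its orthogonal complement, so it is bijective. By the convergence of $h_i$, both maps in the statement are bijective on $U$ for large $n$, and
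\begin{equation}\label{eq:inv}
\bigl|[F\wedge\,\cdot\,]^{-1}\bigr|\le Cr^2,\qquad\bigl|\nabla[F\wedge\,\cdot\,]^{-1}\bigr|\le Cr\qquad\text{on }U .
\end{equation}

Away from the $x_i$, the bundle $\ad P$ is $\Lambda^+$ with the Levi-Civita connection of $\varphi^2g_0$. The identity map of $\Lambda^+$ thus defines a self-dual $\ad P$-valued $2$-form $\omega_0$ that is parallel for this metric. In particular $D\omega_0=0$, and $|\omega_0|$ is a universal multiple of $\varphi^2$.

Let $\chi$ be a smooth function that vanishes where $\min_i|x-x_i|\le r$, equals $1$ where $\min_i|x-x_i|\ge2r$, and satisfies $|\nabla^j\chi|\le Cr^{-j}$ for $j=0,1,2$. Put $\omega=\chi\omega_0$. Then $\|\omega\|_2\ge c$ because $\varphi\ge1/4$, and $\beta=-*(d\chi\wedge\omega_0)$ has compact support in $U$. The description in the coordinates $y$ gives $|\beta|\le Cr^{-1}$ and $|\nabla\beta|\le Cr^{-2}$. So $\|\beta\|_{4/3}\le Cr^{-1}|U|^{3/4}\le Cn^{-1/4}$.

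Finally, define a $3$-form $\gamma$ on $U$ by requiring $\langle[F\wedge e],\gamma\rangle=\langle e,\beta\rangle$ pointwise for all $e$. It has compact support, and $|\nabla\gamma|\le C$ by \eqref{eq:inv}. Since $DDe=[F\wedge e]$,
$$
\Bigl|\int_U\langle e,\beta\rangle\,dv\Bigr|=\Bigl|\int_U\langle De,D^*\gamma\rangle\,dv\Bigr|\le C|U|^{1/2}\|De\|_{L^2(U)} .\qedhere
$$
\end{proof}

We will also use a standard continuation principle. \emph{For a real analytic connection on a real analytic vector bundle over $\Sp^4$, a parallel section over a ball extends to a global parallel section.} Indeed, the holonomy group is connected, and its Lie algebra is generated by the covariant derivatives of the curvature at one point \cite[Chapter II, \S10]{KN}. Instantons are real analytic in local Coulomb gauges, by elliptic regularity.

\begin{proof}[Proof of Theorem~\ref{thm:opt}(i)]
By Proposition~\ref{prop:lin} there is $a\in\Omega^1$ with $D^+a=\omega$. Let $A_\eps=B_0+\eps a$. We keep $n$ fixed and let $\eps\downarrow0$, so that
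\begin{equation}\label{eq:def}
F_{A_\eps}^+=\eps\omega+O(\eps^2),\qquad\delta(A_\eps)=(2+o(1))\,\eps^2\|\omega\|_2^2 .
\end{equation}

\emph{The $L^4$-distance.} Let $B\in\cM$ and $b=A_\eps-B$. By \eqref{eq:expand},
$$
F_{A_\eps}^+=d_{A_\eps}^+b-\tfrac12[b\wedge b]^+ .
$$
Pairing this with $\omega$ and using \eqref{eq:test1}, we obtain
$$
\eps\|\omega\|_2^2\le Cn^{-1/4}\|b\|_4+C_n\bigl(\eps^2+\|b\|_4^2\bigr),
$$
with $C_n$ independent of $\eps$ and $B$. If $\|b\|_4\le\eps^{3/4}$ and $\eps$ is small, this gives $\|b\|_4\ge cn^{1/4}\eps\|\omega\|_2$. For small $\eps$ the same bound holds trivially if $\|b\|_4>\eps^{3/4}$. By \eqref{eq:def}, this is the third inequality in (i).

\emph{The distance of the curvatures.} Suppose that $\eps_m\downarrow0$ and $B_m\in\cM$ satisfy
$$
\|F_{A_{\eps_m}}-F_{B_m}\|_2\le L\eps_m
$$
for some $L$. We show that $L\ge c\sqrt n\,\|\omega\|_2$, passing to subsequences without further mention. Denote by $\operatorname{dist}$ the pointwise distance between $G$-orbits in $\Lambda^2\otimes\ad P$. Then
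\begin{equation}\label{eq:orbit}
\bigl\|\operatorname{dist}(F_{A_{\eps_m}},F_{B_m})\bigr\|_2\le L\eps_m .
\end{equation}
This condition is gauge invariant, so from now on we use only \eqref{eq:orbit} and take $B_m$ smooth. Since $|F_{B_m}|\to|F|$ in $L^2$, no curvature concentrates. By Uhlenbeck's compactness theorem \cite[\S4.4]{DK}, after gauge transformations $B_m$ converges smoothly to an instanton $B_\infty$, and $F_{B_\infty}$ is pointwise conjugate to $F$.

On a small ball in $U$ the map $F:\Lambda^-\to\ad P$ is invertible, so the conjugating rotation is unique and smooth. After a gauge transformation over this ball, $F_{B_\infty}=F$ there. The two Bianchi identities then give $[F\wedge(B_\infty-B_0)]=0$, so $B_\infty=B_0$ on the ball by Lemma~\ref{lem:test}. Our local gauge transformation is thus a parallel homomorphism between the associated vector bundles. By the continuation principle it extends to $\Sp^4$, and we may assume $B_\infty=B_0$.

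Passing to the Coulomb gauge relative to $B_0$ \cite[\S2.3]{DK}, we write $B_m=B_0+b_m$, where $b_m\to0$ smoothly and
$$
D^*b_m=0,\qquad D^+b_m=-\tfrac12[b_m\wedge b_m]^+ .
$$
Let $t_m=\|b_m\|_2+\eps_m$. By elliptic estimates, $b_m/t_m\to b$ smoothly and $\eps_m/t_m\to\tau$, where
$$
D^*b=0,\qquad D^+b=0,\qquad\|b\|_2+\tau=1 .
$$
At a point of $U$ the group $SO(3)$ acts freely on the orbit of $F$, whose tangent space consists of the elements $[F,\xi]$. Hence
$$
t_m^{-1}\operatorname{dist}(F_{A_{\eps_m}},F_{B_m})\to\min_\xi\bigl|D(\tau a-b)-[F,\xi]\bigr|\qquad\text{pointwise on }U .
$$
The minimizer $\xi$ is a smooth section of $\ad P$ over $U$, and $[F,\xi]=DD\xi$. By \eqref{eq:orbit} and Fatou's lemma, the form $e=\tau a-b-D\xi$ satisfies
\begin{equation}\label{eq:e}
\|De\|_{L^2(U)}\le L\tau .
\end{equation}

We claim that $\tau>0$. Otherwise $[F\wedge e]=DDe=0$, so $e=0$ and $b=-D\xi$ on $U$. This says that $(\xi,1)$ is parallel for the connection $(\xi,s)\mapsto(D\xi+sb,\,ds)$ on $\ad P\oplus\R$. That connection is real analytic, because $b$ solves an elliptic system with analytic coefficients. By the continuation principle, $b=-D\xi$ for a global section $\xi$. Together with $D^*b=0$ this forces $b=0$, contradicting $\|b\|_2=1$.

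Since $F$ is anti-self-dual and $\omega$ is self-dual, $D^*\beta=D^*D^*\omega=0$. As $\beta$ has compact support in $U$, it follows that
$$
\int_U\langle e,\beta\rangle\,dv=\int_{\Sp^4}\langle D^+(\tau a-b),\omega\rangle\,dv=\tau\|\omega\|_2^2 .
$$
By \eqref{eq:test2} and \eqref{eq:e}, we get $\|\omega\|_2^2\le Cn^{-1/2}L$. With \eqref{eq:test1} this gives $L\ge c\sqrt n\,\|\omega\|_2$, as claimed.

In view of \eqref{eq:def}, the first inequality in (i) holds for $A=A_\eps$ and all small $\eps$. The second one follows from the first and \eqref{eq:curv} if $\|A-B\|_A\le1$, and it is trivial for small $\eps$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}(ii)]
We graft a small anti-instanton onto a smooth instanton $B_1$ of instanton number $k+1$, in the manner of \cite{T1}. Use stereographic coordinates $z$ centred at a point $x_0$. In a radial gauge, $B_1=O(|z|)$, and we cut it off so that it vanishes for $|z|\le2\sqrt\lambda$ and is unchanged for $|z|\ge3\sqrt\lambda$. The standard self-dual connection of scale $\lambda$ and energy $8\pi^2$ is $O(\lambda^2|z|^{-3})$ in the singular gauge. We cut it off so that it is unchanged for $|z|\le\sqrt\lambda/2$ and vanishes for $|z|\ge\sqrt\lambda$. Each modification changes the curvature by $O(\lambda)$ in $L^2$.

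Joining the two pieces gives a smooth connection $A_\lambda$. As $\lambda\to0$, the measures $|F_{A_\lambda}^+|^2dv$ converge weakly to $8\pi^2$ times the Dirac mass at $x_0$, and $|F_{A_\lambda}^-|^2dv$ converges weakly to $|F_{B_1}|^2dv$. By \eqref{eq:cw}, the instanton number is $k$ for small $\lambda$, and $\delta(A_\lambda)\to16\pi^2$.

Let $\eta>0$. Using a logarithmic cut-off, choose a smooth function $0\le\chi\le1$ that equals $1$ near $x_0$ and satisfies $\|d\chi\|_4\le\eta$ and $\int\chi|F_{B_1}|^2\,dv\le4\pi^2$. For $A=A_\lambda$, $B\in\cM$ and $b=A-B$ we have the Chern--Simons identity
$$
\langle F_A\wedge F_A\rangle-\langle F_B\wedge F_B\rangle=d\,\bigl\langle b\wedge\bigl(F_A+F_B-\tfrac16[b\wedge b]\bigr)\bigr\rangle,
$$
which holds for $H^1$-connections in the sense of distributions by density. Its left side equals $(|F_A^+|^2-|F_A^-|^2+|F_B|^2)\,dv$. Testing with $\chi$, we find for all small $\lambda$ and all $B\in\cM$ that
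$$
2\pi^2\le\int_{\Sp^4}\chi\bigl(|F_A^+|^2-|F_A^-|^2\bigr)\,dv\le C\eta\bigl(K\|b\|_4+\|b\|_4^3\bigr).
$$
Since $\eta$ is arbitrary, $\inf_{B\in\cM}\|A_\lambda-B\|_4\to\infty$ as $\lambda\to0$.
\end{proof}

\end{document}
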